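# Higher higher Teichmüller spaces for manifolds with cusps and with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beyrer and Kassel proved that the $\mathbb H^{p,q}$-convex cocompact representations of a hyperbolic group of virtual cohomological dimension $p$ form a union of connected components of its representation variety in $\mathrm{PO}(p,q+1)$. We extend this theorem, and its non-hyperbolic version, from closed $p$-manifolds to acylindrical $p$-manifolds with boundary. Convex cocompactness can be lost only when a boundary group stops being Anosov. For cusps, no boundary condition is needed when $p\ge q+4$: for every finite-volume hyperbolic $p$-manifold, the whole component of the Fuchsian representation is discrete and faithful. This bound is optimal for $q=1,2$.

## 1. Introduction

Fix $p\ge2$ and $q\ge1$. Let $E=\mathbb R^{p+q+1}$ carry a form $b$ of signature $(p,q+1)$, and set
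$$G=\mathrm O(b),\qquad \langle x,y\rangle=-b(x,y),\qquad H=\{x:\langle x,x\rangle=1\}.$$
Thus $H$ is the double cover of $\mathbb H^{p,q}$. A *sheet* is a connected smooth $p$-dimensional submanifold of $H$ on which $b$ induces a complete Riemannian metric. A representation is *proper* if it has finite kernel and discrete image. Let $\mathcal S\subset\mathrm{Hom}(\Gamma,G)$ be the set of proper representations that preserve a sheet.

### Known results

Extending work of Mess [Me] and Barbot [Ba], and using the work of Seppi–Smith–Toulisse [SST], Beyrer and Kassel proved the following for finitely generated groups with $\operatorname{vcd}\Gamma=p$.

* If $\Gamma$ is hyperbolic, the $\mathbb H^{p,q}$-convex cocompact representations form a union of components of $\mathrm{Hom}(\Gamma,\mathrm{PO}(p,q+1))$ [BK, Theorem 1.3].
* If $\Gamma$ has no infinite nilpotent normal subgroup, the image of $\mathcal S$ is a union of components of that space [BK, Theorems 1.18–1.19].

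Viaggi [V] gave a short proof of the second statement. He also showed that, for every finitely generated group, the representations preserving a maximal sheet have closed image in the character variety.

The statements about components fail in general when $\operatorname{vcd}\Gamma<p$ [BK, Remark 1.7]. For $p=2$, surfaces with boundary are treated by the theory of maximal representations [BIW]. For $p\ge3$, the results I know for manifolds with cusps or boundary are local. An example is the stability of relatively Anosov representations under small deformations that fix the peripheral conjugacy classes [ZZ]. In convex projective geometry, global results with cusps are due to Marseglia, Cooper–Long–Tillmann [CLT] and Cooper–Tillmann [CT].

### New results

**Definition.** Let $\Gamma$ be a virtually torsion-free group with no infinite nilpotent normal subgroup. Suppose it acts smoothly, properly and cocompactly on a contractible $p$-manifold $Y$ with possibly empty boundary. The stabilizers $\Gamma_B$ of the components $B$ of $\partial Y$ are the *boundary groups*. The pair $(\Gamma,Y)$ is *admissible* if every $B$ is contractible and
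$$\operatorname{vcd}(\Gamma_B\cap\Gamma_{B'})\le p-3\qquad\text{for }B\ne B'.$$

For $p\ge3$, examples come from all finite-volume hyperbolic $p$-manifolds and from all compact hyperbolic $p$-manifolds with totally geodesic boundary. If $\partial Y\neq\emptyset$, then $\operatorname{vcd}\Gamma=p-1$.

**Theorem A.** *Let $(\Gamma,Y)$ be admissible, with $\Gamma$ hyperbolic and the boundary groups quasiconvex. Let $\mathcal A\subset\mathrm{Hom}(\Gamma,\mathrm{PO}(p,q+1))$ be the open set of representations that are $P_1$-Anosov on every boundary group. Then the $\mathbb H^{p,q}$-convex cocompact representations form a union of connected components of $\mathcal A$.*

**Theorem B.** *Let $(\Gamma,Y)$ be admissible.*

1. *$\mathcal S$ is closed in $\mathrm{Hom}(\Gamma,G)$.*
2. *Let $\mathcal R$ be the set of representations for which each boundary group fixes a vector $v\ne0$ with $b(v,v)\ge0$. Then $\mathcal S\cap\mathcal R$ is a union of connected components of $\mathcal R$.*
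3. *If the boundary groups are virtually abelian and $p\ge q+4$, then $\mathcal S$ is a union of connected components of the whole space $\mathrm{Hom}(\Gamma,G)$.*

The two theorems of Beyrer–Kassel are the case $\partial Y=\emptyset$ of Theorems A and B(2). Indeed, if their set of representations is non-empty, an invariant sheet serves as $Y$.

Call a subgroup of $G$ *parabolic* if it fixes a non-zero null vector and all its eigenvalues have modulus one.

**Corollary C.** *Let $\Gamma$ be the fundamental group of a finite-volume hyperbolic $p$-manifold, $p\ge3$. Let $\rho_0:\Gamma\to\mathrm O_+(p,1)\subset G$ be its holonomy.*

1. *If $p\ge q+4$, the component of $\rho_0$ in $\mathrm{Hom}(\Gamma,G)$, or in $\mathrm{Hom}(\Gamma,\mathrm{PO}(p,q+1))$, consists of discrete and faithful representations.*
2. *For every $q$, the component of $\rho_0$ among the representations that send cusp groups to parabolic groups consists of relatively $P_1$-Anosov representations.*

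Section 9 shows that the components in (1) contain Zariski-dense representations for suitable cusped manifolds. They are therefore new higher higher Teichmüller spaces. It also shows that (1) is false for $q\in\{1,2\}$ and $3\le p\le q+3$. I do not know whether the bound is optimal for $q\ge3$.

The proof of Theorem A needs invariant sheets for groups whose limit set is not a sphere. These are supplied by the following result, which has no hypothesis on the group.

**Theorem D.** *A subgroup of $G$ preserves a sheet if and only if it preserves a non-empty open convex cone in $\{\langle x,x\rangle>0\}$ whose closure contains no line. In particular, every $\mathbb H^{p,q}$-convex cocompact group preserves a complete maximal spacelike $p$-submanifold.*

### Quoted results

Write $E=\mathbb R^p\oplus\mathbb R^{q+1}$, with $b(x,x)=|u|^2-|w|^2$ for $x=(u,w)$.

**(Q1)** [SST, Theorem A]. Let $L$ be the cone over the graph of a $1$-Lipschitz map $\mathbb S^{p-1}\to\mathbb S^q$. If $L$ contains no two opposite vectors, it is the asymptotic cone of exactly one maximal (zero mean curvature) sheet. See [BK, §3.1] for this description of the boundary data.

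**(Q2)** [SST, Theorem 5.3]. The group $G$ acts cocompactly on the space of pointed maximal sheets, with the topology of smooth convergence on compact sets.

**(Q3)** (Kazhdan–Margulis–Zassenhaus; see [BK, §2.8].) For a finitely generated group with no infinite nilpotent normal subgroup, the discrete faithful representations into $G$ form a closed set.

**(Q4)** [DGK1, DGK2]. A representation of a hyperbolic group is $\mathbb H^{p,q}$-convex cocompact if and only if it is $P_1$-Anosov with *negative* limit set. Negative means that the limit set lifts to $E$ so that $\langle\xi,\eta\rangle>0$ for lifts of distinct points. Such representations form an open set, and each preserves a non-empty properly convex open subset of $\mathbb H^{p,q}$.

**(Q5)** [CG]. A linear group whose eigenvalues all have modulus one preserves a flag and acts by bounded groups on the successive quotients. Hence its non-zero orbits stay away from $0$. If it is finitely generated, its norms grow at most polynomially in the word length.

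We also use that a virtually torsion-free group acting properly on a contractible $n$-manifold without boundary has $\operatorname{vcd}\le n$, with equality exactly when the action is cocompact.

## 2. Sheets

Let $X$ be the symmetric space of maximal $b$-negative subspaces of $E$. Each $T\in X$ gives a splitting $x=(u,w)\in T^\perp\oplus T$ and a Euclidean norm $|\cdot|_T$, with $|\langle x,y\rangle|\le|x|_T|y|_T$. We fix $T_0\in X$ and omit it from the notation. For $g\in G$ we have $\|g^{-1}\|=\|g\|$. Put $f_v=\langle v,\cdot\rangle$.

The first lemma is essentially standard (compare [SST, BK]). It holds in every signature.

**Lemma 2.1.** *Let $M\to H$ be an immersion of a connected $p$-manifold inducing a complete Riemannian metric.*

(a) *For each $T\in X$, the projection $u:M\to T^\perp$ is a diffeomorphism. Thus $M$ is a closed embedded sheet, and it meets $T$ in exactly one point $r(T)$.*

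(b) *On $M$ we have $|\nabla f_v|^2\ge f_v^2+b(v,v)$. If $v\ne0$ and $b(v,v)\ge0$, then $f_v$ has no critical point.*

(c) *Distinct $x,y\in M$ satisfy $\langle x,y\rangle=\cosh L$ with $L>0$. They are joined by a path $m:[0,L]\to M$ of speed at most $1$ with $\langle m(s),m(t)\rangle\le\cosh(t-s)$.*

*Proof.* (a) The map $\varphi(u,w)=(u,|w|)$ from $M$ to the hyperboloid $\mathbb H^p$ does not decrease lengths of tangent vectors. By completeness it is a covering, hence a diffeomorphism. Note also that $\langle x,y\rangle\le\cosh d(\varphi x,\varphi y)$.

(b) Decompose $v$ along $\mathbb Rx$, $T_xM$ and the negative definite normal space to get the inequality. The point $x$ is critical exactly when $v$ lies in the negative definite space $(T_xM)^\perp$.

(c) If $|\langle x,y\rangle|<1$, then $x,y$ lie in a common $T$, contrary to (a). So $f_x\ge1$ by connectedness. If $f_x(y)=1$, then $y$ is critical, so $x,y\in(T_yM)^\perp\in X$ and $x=y$.

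Now take $T=\mathbb Rx\oplus T'$ with $T'$ orthogonal to $x$ and $y$. Then $d(\varphi x,\varphi y)=L$. Let $m$ be the preimage under $\varphi$ of the geodesic. ∎

For $N\subset M$, let $\Lambda(N)$ be the set of non-zero limits of $t_nx_n$ with $x_n\in N$ and $t_n\to0^+$. Put $\Lambda=\Lambda(M)$. It consists of null vectors, and $\langle\Lambda,\Lambda\rangle\ge0$. For $\xi\in\Lambda$, the function $f_\xi$ is non-negative and has no critical point, so
$$\langle\Lambda,M\rangle>0.\tag{2.1}$$
By Cauchy–Schwarz,
$$\text{null vectors }\xi,\eta\text{ with }u(\xi)=u(\eta)\text{ and }\langle\xi,\eta\rangle\ge0\text{ are equal.}\tag{2.2}$$
So $u:\Lambda\to T_0^\perp\setminus\{0\}$ is a bijection, and $\Lambda$ satisfies the hypothesis of (Q1). By uniqueness in (Q1), a group preserving a sheet preserves a maximal sheet.

**Lemma 2.2.** *Let $C\subset M$ be compact. Uniformly for $c,c'\in C$ and $g\in G$ preserving $M$,*
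$$\langle c,gc'\rangle\asymp|gc'|\asymp\|g\|.$$
*If such elements $g_n$ satisfy $\|g_n\|\to\infty$ and $g_n/\|g_n\|\to A$, then $A(M)\subset\Lambda$ and $A(E)=A(\operatorname{span}M)$.*

*Proof.* By (2.1) and compactness, $\langle c,y\rangle\asymp|y|$ for $y\in M$. For fixed $y\in M$ this gives
$$|gy|\asymp\langle c,gy\rangle=\langle g^{-1}c,y\rangle\asymp|g^{-1}c|\asymp\langle c,gc'\rangle.$$
Apply this to a basis of $\operatorname{span}M$ contained in $M$. That span contains a positive $p$-plane. So its orthogonal is a negative definite complement, on which the elements $g$ are uniformly bounded. All claims follow. ∎

In particular, a representation preserving $M$ is proper if and only if it acts properly on $M$.

**Lemma 2.3.** *Let $V$ be totally isotropic of dimension $k$. If $M\cap V^\perp\ne\emptyset$, it projects isometrically onto a sheet of $V^\perp/V$. In particular it is diffeomorphic to $\mathbb R^{p-k}$.*

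*Proof.* By Lemma 2.1(b), the natural map $M\to V^*$ is a submersion. So $M\cap V^\perp$ is a complete submanifold of dimension $p-k$. By Lemma 2.1(a), each component projects isometrically onto a sheet of $V^\perp/V$.

Any two components contain points $x,y$ projecting into the same maximal negative subspace. Then $\langle x,y\rangle\le1$, so $x=y$. ∎

## 3. Proof of Theorem D

Suppose $\Delta<G$ preserves a sheet $M$, and let $o\in M$. Since $\langle o,go\rangle\gtrsim\|g\|$, there is a ball $O\subset E$ about $o$ with $\langle O,gO\rangle>0$ for all $g\in\Delta$. The convex cone generated by $\Delta O$ is as required.

Conversely, let $K_0$ be a cone as in the statement. For a cone $K$, put $K^*=\{y:\langle y,K\rangle\ge0\}$. We construct an invariant self-dual cone and extract a sphere from it. The extraction is modelled on the theory of self-dual representations of maximal monotone operators (Fitzpatrick, Burachik–Svaiter).

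**Step 1: $K_0$ meets $\operatorname{int}K_0^*$.** Both sets are non-empty, open and convex. If they are disjoint, some $v$ satisfies $\langle v,K_0\rangle>0\ge\langle v,K_0^*\rangle$. Then $-v\in\overline{K_0}$, so $\langle v,v\rangle\le0$. For $x\in K_0$ and large $t$, we get $x-tv\in K_0$ but $\langle x-tv,x-tv\rangle<0$, a contradiction.

**Step 2: an invariant self-dual cone.** By Zorn's lemma, there is a maximal closed convex invariant cone $K$ with
$$\overline{K_0}\cap K_0^*\subset K\subset K^*.$$
It has non-empty interior by Step 1. Suppose $K\ne K^*$. Then there is a point $y\in\partial K\cap\operatorname{int}K^*$.

Fix $z\in\operatorname{int}K$, so that $\langle z,\cdot\rangle\asymp|\cdot|$ on $K^*$. Choose $\varepsilon>0$ with $y\pm\varepsilon e\in K^*$ for all unit vectors $e$. For $g\in\Delta$,
$$|g(y+\varepsilon e)|\lesssim\langle z,g(y+\varepsilon e)\rangle\le2\langle z,gy\rangle\lesssim|gy|.$$
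Hence $\|g\|\lesssim|gy|$. Since $gy\in K$ and $y\in\operatorname{int}K^*$, we obtain $\langle y,gy\rangle\gtrsim|gy|\gtrsim\|g\|$.

Every $x$ close enough to $y$ therefore lies in $K^*$ and satisfies $\langle x,gx\rangle\ge0$ for all $g\in\Delta$. Choose such an $x\notin K$. The closed convex cone generated by $K\cup\Delta x$ lies in its own dual, contradicting maximality. So $K=K^*$.

**Step 3: the sphere.** Let $J(u,w)=(-u,w)$. The Euclidean polar cone of $K$ is $-JK^*=-JK$. For a unit vector $u$, Moreau's decomposition gives
$$(2u,0)=a-Ja',\qquad a,a'\in K,\quad\langle a,a'\rangle=0.$$
Thus $a=(u_1,w)$ and $a'=(u_2,w)$, with $u_1+u_2=2u$ and $u_1\cdot u_2=|w|^2$. As $K\subset K^*$, we have $|u_i|\le|w|$. This forces $u_1=u_2=u$ and $|w|=1$.

So $K$ contains a null vector $(u,w(u))$ over each unit $u$, and it is unique by (2.2). The inequality $\langle K,K\rangle\ge0$ says that $w$ is $1$-Lipschitz. Also $K$ contains no line. By (Q1), the non-zero null vectors of $K$ form the asymptotic cone of a unique maximal sheet, which is therefore $\Delta$-invariant.

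Finally, a convex cocompact subgroup of $\mathrm{PO}(p,q+1)$ lifts to a subgroup of $G$ preserving a cone over the convex set of (Q4). This proves the last assertion. ∎

## 4. A compact core

From now until Section 9, $(\Gamma,Y)$ is admissible. Fix a torsion-free normal subgroup $\Gamma_0$ of finite index. The next lemma is in the spirit of coarse Alexander duality [KK]. It assumes nothing about the boundary holonomy.

**Lemma 4.1.** *Let $\rho\in\mathcal S$ preserve a sheet $M$. The boundary groups have infinite index in $\Gamma$. Moreover, there is a closed invariant cocompact set $W\subset M$, containing any prescribed compact set, such that*
$$M\setminus W=\bigsqcup_BU_B.$$
*Here $U_B$ is open, $\gamma U_B=U_{\gamma B}$, and the frontier $\partial U_B$ is compact modulo $\Gamma_B$. For $P=\Gamma_B\cap\Gamma_0$, the set $U_B/P$ is a neighbourhood of exactly one of the two ends of $M/P$.*

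*Proof.* If $\partial Y=\emptyset$, then $\operatorname{vcd}\Gamma=p$ and we take $W=M$. Assume $\partial Y\ne\emptyset$, and use coefficients in $\mathbb Z/2$. A connected non-compact manifold $N$ has an exact sequence
$$0\to\mathbb Z/2\to H^0_\infty(N)\xrightarrow{\ \delta\ }H^1_c(N)\to H^1(N),\tag{4.1}$$
where $H^0_\infty(N)$ is the space of locally constant functions on the ends. Choose a $\Gamma_0$-equivariant map $h:Y\to M$. The induced map $Y/P\to M/P$ is proper and is a homotopy equivalence.

*The manifold $Y/P$ has one end.* The inclusion of the closed manifold $B/P$ in $Y/P$ is a homotopy equivalence. By admissibility, the other boundary components have no homology in degrees $\ge p-2$. Hence
$$H^1_c(Y/P)\cong H_{p-1}(Y/P,\partial(Y/P))=0.$$
Also $Y/P$ is non-compact, since otherwise $[B/P]$ would vanish in its homology. So $P$ has infinite index and $Y/P$ has one end.

*The manifold $M/P$ has two ends.* We have $H^1_c(M/P)\cong H_{p-1}(M/P)=\mathbb Z/2$. Its map to $H^1(M/P)\cong H^1(Y/P)$ factors through $H^1_c(Y/P)=0$. By (4.1) there are exactly two ends. A compact hypersurface cutting off either end represents the generator $h_*[B/P]$. Let $e_B$ be the end not approached by $Y/P$.

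*Definition of $U_B$.* Let $W_0$ be a closed $\Gamma$-invariant cocompact set containing the prescribed compact set. Take it so large that, for each $B$, the set $W_0/P$ contains a compact set separating the two ends.

Since $W_0$ is at finite Hausdorff distance from $h(Y)$, the set $W_0/P$ misses a neighbourhood of $e_B$ and approaches the other end. Let $U_B$ be the preimage of the component of $(M\setminus W_0)/P$ that is a neighbourhood of $e_B$. This construction is $\Gamma$-equivariant, and $\partial U_B/P$ is compact.

*Disjointness.* Let $U$ be a component of $U_B$, with stabilizer $P_U$ in $P$. The set $U/P_U=U_B/P$ carries the generator of $H_{p-1}(M/P)$. So $H_{p-1}(B/P_U)\cong H_{p-1}(M/P_U)\ne0$, and $P_U$ has finite index in $P$.

Thus $P_U$ acts cocompactly on the non-empty set $\partial U$. By properness, it has finite index in the stabilizer of $U$ in $\Gamma$. If $U_B$ meets $U_{B'}$, they share such a component. Then $\Gamma_B$ and $\Gamma_{B'}$ are commensurable, so $B=B'$.

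*Cocompactness.* Put $W=M\setminus\bigsqcup U_B$. In $M/\Gamma_0$, the complement of $W/\Gamma_0$ is a finite disjoint union of sets $U_B/P$, one for each boundary component of $Y/\Gamma_0$. Let $\chi\in H^0_\infty(M/\Gamma_0)$ be its indicator function. Then $\delta\chi$ is Poincaré dual to $h_*[\partial(Y/\Gamma_0)]=0$. By (4.1), $\chi$ is constant, hence equal to $1$. So $W/\Gamma_0$ is compact. ∎

## 5. Closedness: proof of Theorem B(1)

Fix a finite generating set $F$ of $\Gamma$.

**Lemma 5.1.** *No $\sigma\in\mathcal S$ preserves a non-zero totally isotropic subspace.*

*Proof.* Let $M$ be an invariant sheet. We first claim that, for each $R$, the set
$$\{x\in M:d_M(x,\sigma(s)x)\le R\text{ for all }s\in F\}$$
is bounded.

Suppose a point $x$ of this set lies in $U_B$ at distance more than $R$ from $W$. Then every $s\in F$ stabilizes $B$, which contradicts Lemma 4.1. So $x=\sigma(\gamma)y$ with $y$ in a fixed compact set. By properness, the elements $\gamma^{-1}s\gamma$ lie in a fixed finite set. Hence $\gamma$ lies in finitely many cosets of the centre of $\Gamma$, which is finite. This proves the claim.

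Now let $V\ne0$ be invariant and totally isotropic. Write $E=V\oplus E'\oplus V'$, with $V'$ isotropic and dual to $V$, and $E'=(V\oplus V')^\perp$. Let $a_t\in G$ act on these summands by $e^t,1,e^{-t}$. The elements $a_t^{-1}\sigma(s)a_t$ are bounded for $t\ge0$.

Put $x_t=r(a_tT_0)$, a unit vector for $|\cdot|_{a_tT_0}$. Then $\langle x_t,\sigma(s)x_t\rangle$ is bounded. By Lemma 2.1(c) and the claim, $x_t$ is bounded. For $v\in V$,
$$|\langle x_t,v\rangle|\le|a_t^{-1}v|=e^{-t}|v|.$$
So $x_t$ accumulates at a point of $M\cap V^\perp$.

By Lemma 2.3, $\Gamma$ acts properly on a contractible manifold of dimension at most $p-1$. If $\partial Y=\emptyset$, this contradicts $\operatorname{vcd}\Gamma=p$. Otherwise a boundary group acts cocompactly on this manifold and so has finite index, contradicting Lemma 4.1. ∎

Let $\rho_n\in\mathcal S$ converge to $\rho$. We first renormalize, following Viaggi [V].

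Choose invariant maximal sheets $M_n$, and let $o_n$ be the point of $M_n\cap T_0$. Since $\langle o_n,\rho_n(s)o_n\rangle\le\|\rho_n(s)\|$, the distances $d_{M_n}(o_n,\rho_n(s)o_n)$ are bounded. By (Q2), along a subsequence there are $g_n\in G$ such that $g_n(M_n,o_n)$ converges to a pointed sheet $(M,o)$.

Put $\sigma_n=g_n\rho_ng_n^{-1}$. The element $\sigma_n(s)$ sends the tangent space of $g_nM_n$ at $g_no_n$ to the tangent space at a point at bounded distance. These tangent spaces stay in a compact set of positive $p$-planes, and $G$ acts properly on positive $p$-planes. So a subsequence of $\sigma_n$ converges to a representation $\sigma$ preserving $M$.

The group $\Gamma_0$ has no infinite nilpotent normal subgroup. Otherwise, by Fitting's theorem, the product of the finitely many $\Gamma$-conjugates of that subgroup would be one for $\Gamma$. By (Q3), $\sigma|_{\Gamma_0}$ is discrete and faithful. Hence $\sigma\in\mathcal S$.

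The elements $\sigma_n(s)$ have bounded displacement at both $T_0$ and $g_nT_0$ in $X$. By convexity, they have bounded displacement on the segment between these points. If $g_n$ were unbounded, $\sigma(\Gamma)$ would fix a point of the visual boundary of $X$. It would then preserve a non-zero totally isotropic subspace, contrary to Lemma 5.1.

So a subsequence of $g_n$ converges to some $g$, and $\rho=g^{-1}\sigma g\in\mathcal S$. ∎

## 6. Openness: proof of Theorem B(2)

As in [CLT], we deform a compact core and then attach new ends.

**Lemma 6.1.** *Let $P$ act properly on a sheet $M$, with $\operatorname{vcd}P=p-1$. Suppose $P$ fixes $v\ne0$ with $b(v,v)\ge0$. Then $M$ is $P$-equivariantly diffeomorphic to $\Sigma\times f_v(M)$, with $f_v$ as the second projection, and $\Sigma/P$ is compact.*

*Proof.* Write $f=f_v$. The vector field $\nabla f/|\nabla f|^2$ has norm at most $(f^2+b(v,v))^{-1/2}$. Its flow therefore trivializes $f$ over $\mathbb R$ if $b(v,v)>0$, and over each open half-line if $v$ is null.

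This gives the product structure, unless $v$ is null and $\Sigma=f^{-1}(0)\neq\emptyset$. In that case $\Sigma$ is contractible by Lemma 2.3, hence cocompact. The flow from $\Sigma$ then exists for a uniform short time, and so for all time. Its image is open and closed, so it is all of $M$.

In every case the level sets are contractible, hence cocompact. ∎

**Lemma 6.2.** *Let $\Gamma$ act properly and cocompactly on a connected $p$-manifold $N$ with boundary. Let $\iota:N\to H$ be a $\rho$-equivariant spacelike immersion. Suppose that the stabilizer of each boundary component $\Sigma$ fixes a vector $v\ne0$ with $b(v,v)\ge0$, and that $f_v\circ\iota$ equals a constant $c\ne0$ on $\Sigma$. Then $\rho\in\mathcal S$.*

*Proof.* We treat one $\Sigma$ in each orbit and extend equivariantly. Put $a=\sqrt{c^2+b(v,v)}$. The hypersurface $H_c=\{y\in H:f_v(y)=c\}$ has spacelike unit normal $\nu(y)=\pm(cy-v)/a$. Define
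$$\Phi(t,y)=(\cosh t)\,y+(\sinh t)\,\nu(y),\qquad\phi(t)=\cosh t\pm\frac ca\sinh t.$$
Since $|c|\le a$, we have $\phi(t)>0$ for all $t$. The map $\Phi:\mathbb R\times H_c\to H$ pulls the metric back to $dt^2+\phi(t)^2b$, and $f_v\circ\Phi$ depends only on $t$.

Choose the sign so that $t$ increases outwards along $\Sigma$. The gradient flow of $f_v\circ\iota$ gives an equivariant collar $(-\varepsilon_0,0]\times\Sigma$ on which
$$\iota(t,x)=\Phi(t,y(t,x)),\qquad b(\partial_ty,d_xy)=0.$$
For small $\varepsilon$, choose a smooth function $\tau:(-\varepsilon_0,\infty)\to(-\varepsilon_0,0]$ with $0\le\tau'\le1$. Require that $\tau(t)=t$ for $t\le-\varepsilon$ and that $\tau$ is constant for $t\ge0$.

The map $\Phi(t,y(\tau(t),x))$ induces the metric
$$\big(1+\tau'(t)^2\phi(t)^2\,b(\partial_ty,\partial_ty)\big)\,dt^2+\phi(t)^2\,b(d_xy,d_xy),$$
where the derivatives of $y$ are evaluated at $(\tau(t),x)$. By cocompactness, $1+b(\partial_ty,\partial_ty)$ has a positive lower bound on $\{0\}\times\Sigma$. So this metric is positive definite when $\varepsilon$ is small. For $t\ge0$ it is a warped product $dt^2+\phi(t)^2g_\Sigma$.

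We obtain a complete equivariant spacelike immersion of $N\cup(\partial N\times[0,\infty))$. By Lemma 2.1 it is an embedded sheet, and $\Gamma$ acts properly on it. ∎

Let $\rho_n\in\mathcal R$ converge to $\rho\in\mathcal S$, with invariant sheet $M$. In view of Theorem B(1), it suffices to show that a subsequence of $\rho_n$ lies in $\mathcal S$.

For each $B$ in a finite set of orbit representatives, choose a Euclidean unit vector $v_{B,n}$ fixed by $\rho_n(\Gamma_B)$, with $b(v_{B,n},v_{B,n})\ge0$. Pass to a subsequence so that $v_{B,n}\to v_B$.

By Lemmas 4.1 and 6.1, there is $c_B\ne0$ such that one closed side $D_B$ of the level $\Sigma_B=\{f_{v_B}=c_B\}$ lies in $U_B$. The translates of the sets $D_B$ are pairwise disjoint. Removing their interiors from $M$ leaves a connected cocompact manifold $N$.

We now use the Ehresmann–Thurston argument. Choose a compactly supported smooth function $\chi$ on $M$ with $\sum_\gamma\chi(\rho(\gamma)^{-1}x)=1$, and put
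$$j_n(x)=\sum_{\gamma\in\Gamma}\chi(\rho(\gamma)^{-1}x)\,\rho_n(\gamma)\rho(\gamma)^{-1}x.$$
This map is $\rho_n$-equivariant and converges to the inclusion smoothly on compact sets. For large $n$, its normalization $\iota_n=j_n/\langle j_n,j_n\rangle^{1/2}$ is a spacelike immersion of a cocompact neighbourhood of $N$.

The $\Gamma_B$-invariant function $f_{v_{B,n}}\circ\iota_n$ converges smoothly to $f_{v_B}$ on a cocompact collar of $\Sigma_B$. So its level $c_B$ in that collar is a small graph over $\Sigma_B$. Move the boundary of $N$ to these graphs and apply Lemma 6.2. This gives $\rho_n\in\mathcal S$. ∎

## 7. Abelian boundary groups: proof of Theorem B(3)

Put $d=p-1$. The hypothesis $p\ge q+4$ says exactly that $\dim E<2d$.

**Lemma 7.1.** *Let $E'$ be a non-degenerate quadratic space with $\dim E'<2d$. Let $\rho:\mathbb Z^d\to\mathrm O(E')$, and suppose that $\gamma\mapsto\rho(\gamma)x$ is proper for some $x\in E'$. Then there is $m\ge1$ such that, for every $\rho'$ near $\rho$, the fixed space $L$ of $\rho'(m\mathbb Z^d)$ satisfies $L\cap L^\perp\ne0$.*

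*Proof.* By simultaneous approximation, choose $m$ so that the eigenvalues of all the $\rho(me_i)$ have positive real part. For $\rho'$ near $\rho$, let $X_i$ be the principal logarithm of $\rho'(me_i)$. These maps are skew, commute, and depend continuously on $\rho'$. Their common kernel is $L$.

At $\rho'=\rho$, the vectors $X_ix$ are linearly independent. Otherwise a line in $\mathbb R^d$ would fix $x$ under the action $\exp(\sum t_iX_i)$, and the lattice points near that line would contradict properness. Independence persists for $\rho'$ near $\rho$.

Let $X_0$ be a real linear combination of the $X_i$ on which no non-zero joint complex weight vanishes. Write $E'=E_0\oplus E_1$, where $X_0$ is nilpotent on $E_0$ and invertible on $E_1$. This decomposition is orthogonal and invariant under the $X_i$, which are all nilpotent on $E_0$. Write $x=x_0+x_1$.

The form $\omega(y,y')=b(X_0y,y')$ is symplectic on $E_1$. A product of three commuting skew maps is skew, so
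$$\omega(X_ix_1,X_jx_1)=-b(X_jX_0X_ix_1,x_1)=0.$$
Thus the vectors $X_ix_1$ span a space of dimension at most $\frac12\dim E_1<d$. Hence $X_ix_0\ne0$ for some $i$.

Take a longest non-zero product $X_{i_1}\cdots X_{i_k}x_0$. It lies in $L$, and also in $\operatorname{im}X_{i_1}\subset L^\perp$. ∎

By Theorem B(1) and B(2), it suffices to show that $\mathcal R$ is a neighbourhood of each $\rho\in\mathcal S$. Let $M$ be a $\rho$-invariant sheet, let $\rho_n\to\rho$, and let $P$ be a boundary group. We show that, along a subsequence, $\rho_n(P)$ fixes a non-zero null vector.

The group $P$ has a normal subgroup $\mathbb Z^d$ of finite index. Let $P_0=m\mathbb Z^d$ be given by Lemma 7.1. For large $n$, the radical $V_n$ of the fixed space of $\rho_n(P_0)$ is non-zero, totally isotropic and $\rho_n(P)$-invariant. Pass to a subsequence converging in a Grassmannian to a subspace $V$. Then $\rho(P)$ preserves $V$, and $\rho(P_0)$ fixes it pointwise.

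We claim that $f_v$ has no zero on $M$ for $v\in V\setminus\{0\}$. Otherwise, by Lemma 2.3, $P_0$ acts properly on a $d$-dimensional sheet $M'$ of $v^\perp/v$, hence cocompactly. By Lemma 7.1, a finite-index subgroup fixes a non-zero null vector $v'\in v^\perp/v$. Then $f_{v'}$ has a maximum on $M'$, contradicting Lemma 2.1(b).

It follows that $\dim V=1$. Moreover, $\rho(P)$ preserves the ray of $V$ on which $f_v>0$. So the finite group $P/P_0$ acts trivially on $V$. It acts on the lines $V_n$ by characters with values $\pm1$, and these converge to the trivial character. Hence $\rho_n(P)$ fixes $V_n$ pointwise for large $n$. ∎

## 8. The Anosov property

Let $\Gamma$ be relatively hyperbolic. Its Groves–Manning cusped space [GM] is a hyperbolic metric space containing $\Gamma$. We write $d$ for its metric, $(\cdot|\cdot)$ for the Gromov product at $1$, and $Z$ for its boundary. Every point of $Z$ is conical or is the fixed point of a peripheral subgroup [Bo].

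A representation $\rho:\Gamma\to G$ is *relatively $P_1$-Anosov* [ZZ] if there is a continuous equivariant map $\ell$ from $Z$ to null lines with two properties:

* distinct points have non-orthogonal images;
* if $g_n\to z$ and $g_n^{-1}\to z'$, every limit of $\rho(g_n)/\|\rho(g_n)\|$ has image $\ell(z)$ and kernel $\ell(z')^\perp$.

With no peripheral subgroups, this is the usual $P_1$-Anosov property, and it implies that $\rho$ is a quasi-isometric embedding [GGKW].

**Theorem 8.1.** *Let $\rho\in\mathcal S$. Suppose that an invariant, possibly empty, family of boundary components is given, called cusps. Assume that:*

* *$\Gamma$ is hyperbolic relative to the cusp groups, and their images are parabolic;*
* *every other boundary group is hyperbolic, and $\rho$ is $P_1$-Anosov on it.*

*Then $\rho$ is relatively $P_1$-Anosov with negative limit set.*

*Proof.* We write $g$ for $\rho(g)$. Take $M,W,U_B$ as in Lemma 4.1. Choose a compact set $C$ that spans $\operatorname{span}M$ and satisfies $\Gamma C=W$, and fix $o\in C$. Put $\Lambda_B=\Lambda(\partial U_B)$.

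The function $D(g,h)=\log\|g^{-1}h\|$ is a proper left-invariant pseudometric on $\Gamma$. By Lemma 2.2,
$$D(g,h)=\log\langle gc,hc'\rangle+O(1)\qquad(c,c'\in C).$$

**Step 1: the boundary groups.** Let $P=\Gamma_B$ be a cusp group fixing the null vector $v$. We claim that $\Lambda\cap v^\perp\subset\mathbb Rv$.

Suppose $\eta\in\Lambda\cap v^\perp$ has non-zero image $\bar\eta\in v^\perp/v$. Let $\Sigma$ be a level set of $f_v$, which is cocompact by Lemma 6.1. Its tangent spaces project to maximal positive subspaces of $v^\perp/v$. So no non-zero null vector of $v^\perp/v$ is orthogonal to one of them.

By (Q5), the orbit $P\bar\eta$ stays away from $0$. By cocompactness, the gradient of $f_\eta|_\Sigma$ has norm bounded below by a positive constant. As $\Sigma$ is complete, $f_\eta$ is unbounded below, contradicting (2.1). This proves the claim.

For any non-empty compact $C'\subset M$, the function $f_v$ is bounded on $PC'$. After changing the sign of $v$ if necessary, we get
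$$\Lambda(PC')=\mathbb R_{>0}v,\qquad\text{and in particular }\Lambda_B=\mathbb R_{>0}v.\tag{8.1}$$

Now let $P=\Gamma_B$ be an Anosov boundary group, with boundary map $\ell_B$. Each vector of $\Lambda_B$ lies on a line $\ell_B(\omega)$. On $P$, the pseudometric $D$ is quasi-isometric to the word metric.

It is also additive along word geodesics of $P$, up to $O(1)$. If not, there would be $a_n\to\omega$ and $a_n'\to\omega'\ne\omega$ with $\|a_n^{-1}a_n'\|/(\|a_n\|\|a_n'\|)\to0$. This would make $\ell_B(\omega)$ and $\ell_B(\omega')$ orthogonal.

**Step 2: chains.** Any $g,h\in\Gamma$ are joined by a sequence $g=g_0,\dots,g_k=h$ with the following properties, where the constants are uniform:

(i) $D(g,g_i)+D(g_i,h)\le D(g,h)+O(1)$;

(ii) each interval of length $1$ contains $D(g,g_i)$ for only $O(1)$ indices $i$;

(iii) consecutive terms are at bounded word distance or lie in a common peripheral coset.

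To construct it, let $m:[0,L]\to M$ be the path of Lemma 2.1(c) from $go$ to $ho$. In each interval $[j,j+1]$, $j\in\mathbb Z$, mark the first and last times at which $m\in W$, if there are any. For each marked time $t_i$, choose $g_i$ with $m(t_i)\in g_iC$.

Then $D(g_i,g_j)\le|t_i-t_j|+O(1)$, while $D(g,h)=L+O(1)$. The triangle inequality gives
$$D(g_i,g_j)=|t_i-t_j|+O(1).$$
This proves (i) and (ii) for these terms. It also proves (iii) when $t_{i+1}-t_i\le1$.

If $t_{i+1}-t_i>1$, the intervening path lies in one $U_B$, with endpoints in $\partial U_B$. So $g_i,g_{i+1}$ are at bounded word distance from elements $a,a'$ of a single coset of a representative boundary group. Insert $a,a'$ into the sequence. If $B$ is not a cusp, also insert a word geodesic of that coset from $a$ to $a'$. By Step 1, properties (i) and (ii) are preserved.

**Step 3: Gromov products.** Put $R(g,h)=\frac12\big(D(1,g)+D(1,h)-D(g,h)\big)$. We claim that
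$$R(g,h)\to\infty\quad\Longrightarrow\quad(g|h)\to\infty.\tag{8.2}$$
The argument is a summation in the style of Floyd and Karlsson [Ka].

By (i), $D(1,g_i)\ge R(g,h)-O(1)$. By (ii), only $O(n+1)$ indices satisfy $D(1,g_i)\le n$.

We also have $D\lesssim d$ on $\Gamma$. Indeed, a horoball excursion of length $t$ joins elements at peripheral word distance $e^{O(t)}$, and peripheral norms grow polynomially by (Q5).

Next,
$$(g_i|g_{i+1})\ge\tfrac12\min\{d(1,g_i),d(1,g_{i+1})\}-O(1).$$
This is clear for bounded steps. For two points of a peripheral coset, a geodesic between them lies within bounded distance of their two asymptotic vertical rays. The point at depth $t$ on the ray from $g_i$ has distance at least $\max\{t,d(1,g_i)-t\}$ from $1$, which gives the inequality.

For small $\varepsilon>0$, the chain inequality used to construct visual metrics [BH, III.H.3] now yields some $\varepsilon'>0$ with
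$$e^{-\varepsilon(g|h)}\lesssim\sum_ie^{-\varepsilon(g_i|g_{i+1})}\lesssim\sum_ie^{-\varepsilon'D(1,g_i)}\lesssim\sum_{n\ge R(g,h)-O(1)}(n+1)e^{-\varepsilon'n}.$$
This proves (8.2).

**Step 4: fibres.** For $z\in Z$, let $F_z$ be the set of non-zero limits of $t_ng_nc_n$ with $t_n>0$, $c_n\in C$ and $g_n\to z$. These cones are non-empty and equivariant, and their union is $\Lambda(W)$. By a diagonal argument, $\{(z,\xi):\xi\in F_z\}$ is closed in $Z\times(E\setminus\{0\})$.

Suppose that $\xi$ and $\eta$ arise from sequences $g_n$ and $h_n$. If $\langle\xi,\eta\rangle=0$, then $R(g_n,h_n)\to\infty$ by Lemma 2.2. So (8.2) gives
$$\langle F_z,F_{z'}\rangle>0\qquad\text{for }z\ne z'.\tag{8.3}$$
We show that each $F_z$ is a ray.

**Step 5: parabolic points.** By equivariance, assume $z$ is fixed by a representative cusp group $P$, with vector $v$ as in (8.1). Then $v\in F_z$.

Given $g_n\to z$, write $g_n=a_nh_n$, where $a_n\in P$ and $h_n$ minimizes $d(1,\cdot)$ on $Pg_n$. A geodesic from $1$ to $h_n$ cannot enter the horoball of $P$, by minimality. So $h_n$ does not accumulate at $z$, and $a_n\to\infty$.

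Along a subsequence, $h_nc_n/|h_nc_n|\to\eta$, where $\eta$ lies in $\mathbb R_{>0}M$ or in some $F_{z'}$ with $z'\ne z$. In either case $\langle\eta,v\rangle>0$.

By (8.1) and Lemma 2.2, a limit $A$ of $a_n/\|a_n\|$ and its adjoint both have image $\mathbb Rv$. So $A\eta$ is a non-zero multiple of $v$. Hence $F_z=\mathbb R_{>0}v$.

**Step 6: conical points.** Let $z$ be conical, and put $V=\operatorname{span}F_z$. Take any sequence with $g_nz\to z_1$ and $g_n\to z_2\ne z_1$.

For $\xi\in F_z$, the directions of $g_n\xi$ accumulate in $F_{z_1}$, and those of $g_no$ accumulate in $F_{z_2}$. By (8.3),
$$\langle\xi,o\rangle=\langle g_n\xi,g_no\rangle\gtrsim|g_n\xi|\,\|g_n\|$$
for large $n$. By linearity,
$$|g_n\zeta|\lesssim|\zeta|/\|g_n\|\qquad(\zeta\in V).\tag{8.4}$$
In particular $V$ is totally isotropic. Together with Step 5, this shows that every fibre spans a totally isotropic subspace.

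*Case 1: $F_z$ meets some $\Lambda_B$.* By (8.1) and (8.3), $B$ is not a cusp. So $F_z$ meets a line $\ell_B(\omega)$. Choose $g_n\in\Gamma_B$ with $g_n\omega\to\omega_1$ and $g_n\to\omega_2\ne\omega_1$ in the boundary of $\Gamma_B$.

Along a subsequence, $g_nz\to z_1$ and $g_n\to z_2$ in $Z$, and $F_{z_i}$ meets $\ell_B(\omega_i)$. These two lines are not orthogonal, so $z_1\ne z_2$. Thus (8.4) applies to this sequence.

If $\dim V\ge2$, the two smallest singular values of $g_n$ are comparable. Hence so are the two largest, contradicting the Anosov property. So $\dim V=1$.

*Case 2: $F_z$ meets no $\Lambda_B$.* By (8.4), along a subsequence $g_n/\|g_n\|\to A$ and $\|g_n\|\,g_n|_V\to A'$. Then
$$\langle\zeta,y\rangle=\langle A'\zeta,Ay\rangle\qquad(\zeta\in V,\ y\in E).$$
Moreover $A(W)\subset F_{z_2}$ and $A'(F_z)\subset F_{z_1}$.

Fix $\xi\in F_z$. By (8.3) and compactness, uniformly for $y\in W$,
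$$\langle\xi,y\rangle\gtrsim|Ay|,\qquad|\langle\zeta,y\rangle|\lesssim|\zeta|\,|Ay|.$$
So for small $\zeta\in V$, the null vectors $\xi_s=\xi+s\zeta$, $0\le s\le1$, pair non-negatively with $W$, and hence with $\Lambda(W)$.

Let $\eta_s\in\Lambda$ be the vector with $u(\eta_s)=u(\xi_s)$. Whenever $\eta_s\in\Lambda(W)$, (2.2) gives $\eta_s=\xi_s$. This vector is orthogonal to $\xi$, so it lies in $F_z$ by (8.3).

We claim that $\eta_1\in\Lambda(W)$. If not, let $s_0<1$ be the last time with $\eta_{s_0}\in\Lambda(W)$. Identify $M$ with $\mathbb R^p$ by $u$. For each $s>s_0$, a truncated open cone around the direction $u(\eta_s)$ misses $W$, so it lies in one $U_B$. This $B$ is locally constant in $s$, hence constant.

Every truncated open cone around $u(\eta_{s_0})$ therefore meets both $U_B$ and $W$, and so meets $\partial U_B$. Hence $\eta_{s_0}\in\Lambda_B\cap F_z$, a contradiction.

Thus $\xi+\zeta\in F_z$. So $F_z$ is both open and closed in $V\setminus\{0\}$. It contains no two opposite vectors, so $\dim V=1$.

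**Conclusion.** The map $\ell(z)=\mathbb RF_z$ is equivariant. It has closed graph, so it is continuous. By (8.3), distinct points have non-orthogonal images, and the limit set is negative.

If $g_n\to z$ and $g_n^{-1}\to z'$, any limit $A$ of $g_n/\|g_n\|$ sends $C$ into $F_z$. By Lemma 2.2, its image is $\ell(z)$. Likewise its adjoint has image $\ell(z')$, so its kernel is $\ell(z')^\perp$. ∎

**Proof of Theorem A.** The convex cocompact representations form an open set by (Q4). They lie in $\mathcal A$, because the Anosov property passes to quasiconvex subgroups.

Suppose convex cocompact representations $\rho_n$ converge to $\rho\in\mathcal A$. By Theorem D they have lifts in $\mathcal S$. A subsequence of these lifts converges to a lift of $\rho$, which lies in $\mathcal S$ by Theorem B(1). Theorem 8.1, with no cusps, and (Q4) show that $\rho$ is convex cocompact. ∎

**Proof of Corollary C.** Let $Y$ be $\mathbb H^p$ minus an invariant family of open horoballs with disjoint closures, centred at the parabolic points. Then $(\Gamma,Y)$ is admissible and $\rho_0\in\mathcal S$. Proper representations of $\Gamma$ are faithful, since $\Gamma$ is torsion-free.

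Statement (1) for $G$ follows from Theorem B(3). It passes to $\mathrm{PO}(p,q+1)$ because the map between the two representation varieties is closed, and is open since $\Gamma$ is finitely presented. Statement (2) follows from Theorems B(2) and 8.1. ∎

## 9. Examples and sharpness

**Proposition 9.1.** *For all $p\ge3$ and $q\ge1$, there is a non-compact finite-volume hyperbolic $p$-manifold for which $\rho_0$ is a limit of representations whose Zariski closure contains $\mathrm{SO}_0(p,q+1)$.*

*Proof.* We use Johnson–Millson bending [JM], as in [BK, Appendix A].

Consider the infinitely many vectors $n\in\mathbb Z^{p,1}$ with $b(n,n)=1$ that are congruent modulo $3$ to the first basis vector. Any two satisfy $b(n,n')\equiv1\pmod3$, so the corresponding hyperplanes of $\mathbb H^p$ are disjoint.

Choose $q$ of these vectors, and a multiple $m$ of $3$ modulo which they are distinct. Let $\Gamma$ be the level $m$ congruence subgroup of $\mathrm O_+(p,1;\mathbb Z)$. It is a torsion-free non-uniform lattice. We obtain $q$ orbits of disjoint walls, forming a locally finite family. Each wall stabilizer is a lattice in the isometry group of its wall and preserves both sides.

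Let $e_1,\dots,e_q$ be an orthonormal basis of $(\mathbb R^{p,1})^\perp$, and fix $t\ne0$. To a crossing of a wall of the $j$th orbit, in the normal direction $n$, attach the boost $\exp(t\,n\wedge e_j)$. Put
$$\rho_t(\gamma)=\beta_1\cdots\beta_k\,\rho_0(\gamma),$$
where the $\beta_i$ are the boosts along the path from a base chamber to its $\gamma$-translate. This is a representation, and $\rho_t\to\rho_0$ as $t\to0$.

Let $\mathfrak h$ be the Lie algebra of its Zariski closure. Each chamber has at least two walls, so by Borel density the Zariski closure of its stabilizer has Lie algebra $\mathfrak{so}(p,1)$. Hence $\mathfrak h$ contains $\mathfrak{so}(\beta_1\cdots\beta_k\mathbb R^{p,1})$ for every path from the base chamber.

Decompose $\mathfrak h$ under $\mathfrak{so}(p,1)$. This gives a subspace $E'\supset\mathbb R^{p,1}$ with
$$\mathfrak{so}(E')\subset\mathfrak h\subset\mathfrak{so}(E')\oplus\mathfrak{so}(E'^\perp).$$
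The last summand is compact, so every space $\beta_1\cdots\beta_k\mathbb R^{p,1}$ lies in $E'$. Induction along paths gives $e_j\in E'$ for all $j$. Hence $E'=E$. ∎

**Proposition 9.2.** *Let $p\in\{3,4,5\}$ and $p\le q+3$. There is a finite-volume hyperbolic $p$-manifold for which the component of $\rho_0$ contains non-discrete representations.*

*Proof.* The deformation is a pseudo-Riemannian analogue of the reflection-group Dehn fillings in [CLM].

In the upper half-space, consider the region above the unit hemisphere with $|x_i|\le\frac12$ for $1\le i\le p-1$. It has finite volume because $(p-1)/4\le1$. Its dihedral angles are $\pi/2$ and $\pi/3$, so the reflections in its walls generate a lattice $\Delta$.

Let $a_i,a_i'$ be the unit normals of the vertical walls, and $s$ that of the hemisphere. Then
$$b(a_i,a_i')=-1,\qquad b(s,a_i)=b(s,a_i')=-\tfrac12,$$
and vertical normals with different indices are orthogonal.

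Replace the products $b(a_i,a_i')$ by $-c_i$. Here $c_1=\cos\theta$ and $c_2=\dots=c_{p-1}=c>1$, where $c$ is determined for small $\theta>0$ by
$$\frac1{1-\cos\theta}-\frac{p-2}{c-1}=2.$$
Then $c\to1$ as $\theta\to0$.

The new Gram matrix is realized in $\mathbb R^{2,0}\oplus(\mathbb R^{1,1})^{p-2}$. Let $a_i,a_i'$ span the $i$th summand, and put
$$s=-\sum_i\frac{a_i+a_i'}{2(1-c_i)}.$$
Then $b(s,a_i)=b(s,a_i')=-\frac12$, and $b(s,s)=\sum_i\frac1{2(1-c_i)}=1$.

So these Gram matrices have $p$ positive and $p-2\le q+1$ negative eigenvalues. By orthogonal diagonalization, they have realizations in $E$ that stay bounded as $\theta\to0$. The associated reflections satisfy the Coxeter relations and define representations $\rho_\theta:\Delta\to G$.

Take a sequence $\theta\to0$ with $\theta/\pi$ irrational, along which the realizations converge. The limit has the original Gram matrix. Its span contains a positive $p$-plane, so it is non-degenerate, and is therefore a copy of $\mathbb R^{p,1}$. After a fixed conjugation, $\rho_\theta\to\rho_0$.

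Each $\rho_\theta(\Delta)$ contains a rotation of angle $2\theta$, so it is not discrete. The same holds on a torsion-free subgroup $\Gamma$ of finite index. Components of the real algebraic set $\mathrm{Hom}(\Gamma,G)$ are open, so these restrictions eventually lie in the component of $\rho_0$. ∎

## References

[Ba] T. Barbot, *Deformations of Fuchsian AdS representations are quasi-Fuchsian*, J. Differential Geom. 101 (2015).

[BK] J. Beyrer, F. Kassel, *$\mathbb H^{p,q}$-convex cocompactness and higher higher Teichmüller spaces*, Geom. Funct. Anal. 35 (2025); arXiv:2305.15031.

[Bo] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BIW] M. Burger, A. Iozzi, A. Wienhard, *Surface group representations with maximal Toledo invariant*, Ann. of Math. 172 (2010).

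[CLM] S. Choi, G.-S. Lee, L. Marquis, *Convex projective generalized Dehn filling*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[CG] J.-P. Conze, Y. Guivarc'h, *Remarques sur la distalité dans les espaces vectoriels*, C. R. Acad. Sci. Paris 278 (1974).

[CLT] D. Cooper, D. Long, S. Tillmann, *Deforming convex projective manifolds*, Geom. Topol. 22 (2018).

[CT] D. Cooper, S. Tillmann, *The space of properly-convex structures*, arXiv preprint.

[DGK1] J. Danciger, F. Guéritaud, F. Kassel, *Convex cocompactness in pseudo-Riemannian hyperbolic spaces*, Geom. Dedicata 192 (2018).

[DGK2] J. Danciger, F. Guéritaud, F. Kassel, *Convex cocompact actions in real projective geometry*, Ann. Sci. Éc. Norm. Supér. 57 (2024).

[GM] D. Groves, J. Manning, *Dehn filling in relatively hyperbolic groups*, Israel J. Math. 168 (2008).

[GGKW] F. Guéritaud, O. Guichard, F. Kassel, A. Wienhard, *Anosov representations and proper actions*, Geom. Topol. 21 (2017).

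[JM] D. Johnson, J. Millson, *Deformation spaces associated to compact hyperbolic manifolds*, in Discrete groups in geometry and analysis, Birkhäuser, 1987.

[KK] M. Kapovich, B. Kleiner, *Coarse Alexander duality and duality groups*, J. Differential Geom. 69 (2005).

[Ka] A. Karlsson, *Free subgroups of groups with nontrivial Floyd boundary*, Comm. Algebra 31 (2003).

[Me] G. Mess, *Lorentz spacetimes of constant curvature*, Geom. Dedicata 126 (2007).

[SST] A. Seppi, G. Smith, J. Toulisse, *On complete maximal submanifolds in pseudo-hyperbolic space*, arXiv:2305.15103.

[V] G. Viaggi, *Geometric components of representation spaces via robust families of submanifolds*, arXiv:2508.14842.

[ZZ] F. Zhu, A. Zimmer, *Relatively Anosov representations via flows I: theory*, arXiv:2207.14737.
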